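\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newcommand{\eps}{\varepsilon}

\title{On the Stokes operator in a polygon: determination of the domain by the eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study Kac's problem for the Stokes operator with the no-slip condition in a plane polygon or, equivalently, for the buckling of a clamped plate. A trace formed from the resolvent is shown to have a complete asymptotic expansion with nonlocal terms whose exponents depend on the angles. It follows that, for almost all angles and arbitrary side lengths, the eigenvalues determine an $n$-gon among all polygons with at most $n$ vertices, and a convex $n$-gon among all convex polygons.
\end{abstract}

\section*{Introduction}

Kac's question \cite{kac}, whether a plane domain can be recognized from its eigenvalues, has a large literature in the case of the Laplacian. Much less is known for the Stokes eigenvalue problem
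\begin{equation}\label{stokes}
-\Delta v+\nabla p=\Lambda v,\quad \nabla\cdot v=0\ \mbox{ in }\Omega,\qquad v=0\ \mbox{ on }\partial\Omega,
\end{equation}
for which the question was stated explicitly by Liu \cite{liu1}. We answer it for polygons with generic angles. A polygon is the interior $\Omega$ of a simple closed polygonal line with vertices $a_1,\ldots,a_n$ and interior angles $\theta_j\ne\pi$. We set $\mu_j=\pi/\theta_j$. Passing to the stream function (see \cite{gr}), one finds that the eigenvalues $\Lambda_1\le\Lambda_2\le\cdots$ of (\ref{stokes}) are those of the buckling problem
\begin{equation}\label{buck}
\Delta^2\psi+\Lambda\,\Delta\psi=0,\qquad \psi\in H^2_0(\Omega).
\end{equation}

The Weyl law for (\ref{stokes}), proved by M\'etivier \cite{met}, shows that the eigenvalues determine the area. For smooth boundaries, the next two coefficients of the heat trace were investigated in \cite{liu1,liu2}, with a spectral characterization of balls as an application. We know of no uniqueness result for polygons. For the Dirichlet Laplacian, there are noncongruent isospectral polygons \cite{gww}. Positive results concern special families, such as triangles \cite{durso,gm}, non-obtuse trapezoids \cite{hlr} and semi-regular polygons \cite{eg}. One obstacle there is that the heat trace of a polygon has only three terms, up to an exponentially small remainder \cite{bs}. The result nearest to ours is that of Krymski, Levitin, Parnovski, Polterovich and Sher \cite{klpps}. They recover the side lengths and certain functions of the angles of a generic curvilinear polygon from its Steklov eigenvalues.

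We show that there is a countable set ${\cal F}\subset{\mathbb R}$ with the following property. Call the angles of $\Omega$ {\em generic} if no nontrivial rational combination of $\mu_1,\ldots,\mu_n$ belongs to ${\cal F}$. This excludes a set of measure zero in the hyperplane $\sum\theta_j=(n-2)\pi$ and puts no restriction on the sides. Suppose that $\Omega$ has generic angles and that a polygon $\Omega'$ has the same eigenvalues. Then $\Omega'$ is congruent to $\Omega$ in each of the following cases (see Theorem \ref{main}):
\begin{itemize}
\item[(i)] $\Omega'$ has at most $n$ vertices,
\item[(ii)] the angles of $\Omega'$ are generic,
\item[(iii)] $\Omega$ and $\Omega'$ are convex.
\end{itemize}
In (ii) and (iii), the number of vertices of $\Omega'$ is arbitrary. The set ${\cal F}$ contains the rational numbers, but it is not known explicitly. We do not decide whether $\Omega$ is determined among all polygons.

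There are three sections. The first two deal with the singularly perturbed operator
\[
L_\eps=\eps^2\Delta^2-\Delta,\qquad \eps\to0,
\]
which corresponds to the Stokes resolvent at the point $-\eps^{-2}$. In Section 1, we construct solutions of $L_1u=0$ in a sector of opening $\theta$ with a prescribed growth at infinity. Their asymptotics define a coefficient $\kappa(\theta)$, and we prove that it has at most countably many zeros. Section 2 gives a complete expansion of the Green function of $L_\eps$ in $\Omega$. Here we use the boundary layers of Vishik and Lyusternik \cite{vl} and match them with the solutions in the sector. Such matching near corners was developed by Nazarov \cite{naz}; see also \cite{ccdv}.

In Section 3, we return to the eigenvalues. For a certain rational function $\Phi$, we obtain the expansion of $\sum\Phi(\eps^2\Lambda_k)$ as $\eps\to0$ for every polygon (see Theorem \ref{trace}). If the angles are generic, then the coefficient of $\eps^{2\mu_i+2\mu_j}$, $i\ne j$, is an explicit multiple of
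\[
\kappa(\theta_i)\,\kappa(\theta_j)\,\frac{d_i^2d_j^2}{(x_i-x_j)^4}\,,
\]
where $x_j$ are the Schwarz--Christoffel parameters of $\Omega$ and $d_j>0$. Thus the exponents give the angles, and the coefficients give the cross ratios of the points $x_j$.

\section{The singularly perturbed problem in a sector}

All functions are real-valued unless a complex variable is indicated. A function is called {\em clamped} on a part of the boundary if it vanishes there together with its normal derivative. The sign $\sim$ denotes asymptotic expansions which may be differentiated term by term in the space variables any number of times.

\subsection{Boundary layers}

We consider formal series $h=\sum\eps^\gamma h_\gamma$ in a sector or polygon. The exponents $\gamma\ge0$ have no finite accumulation point. The coefficients are smooth up to the open sides and may depend polynomially on $\log\eps$.

Near a side, let $\tau$ be the tangential coordinate and $\nu$ the distance from the side. We regard $q=\eps^{-1}(1-\eps^2\partial_\tau^2)^{1/2}$ as a formal series of differential operators and put
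\begin{eqnarray}
{\cal D}h&=&\big(h+q^{-1}\partial_\nu h\big)\big|_{\nu=0}\,,\nonumber\\
w&=&-\exp\big(\nu/\eps-\nu q\big)\,h(\tau,0)=-\sum_{m\ge0}\eps^mp_m(\nu,\partial_\tau)\,h(\tau,0).\label{layer}
\end{eqnarray}
Here $p_0=1$, and for $m\ge1$ the operator $p_m$ is a linear combination of the operators $\nu^i\partial_\tau^{m+i}$, $1\le i\le m$. In particular, $p_m$ lowers the degree of homogeneity by $m$. In the sense of formal series, we have $(1-\eps^2\Delta)(e^{-\nu/\eps}w)=0$ and
\[
h+e^{-\nu/\eps}w=0,\qquad \partial_\nu\big(h+e^{-\nu/\eps}w\big)=q\,{\cal D}h\qquad\mbox{for }\nu=0.
\]
The series $h$ is called {\em admissible} if $\Delta h=0$ and ${\cal D}h=0$. Then $w$ is divisible by $\eps$, since $q^{-1}$ is. We write
\[
[h]=h+\sum_{\rm sides}\zeta\,e^{-\nu/\eps}\,w.
\]
The cut-off function $\zeta$ is equal to one near the open side, is supported in a thin neighborhood of it, and depends only on the polar angle near its end points.

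We also need finite parts of $[h]$. If the terms with $\gamma>N$ are dropped from $h$ and $w$, the resulting function still vanishes on the sides. Let $g(\tau)$ be its normal derivative. After subtracting $\sum\zeta\nu e^{-\nu/\eps}g$, we get a clamped function, which is denoted by $[h]_N$. If $h$ is admissible, the identities above give
\[
g=\sum_{N<\gamma\le N+1}\eps^{\gamma-1}w_\gamma(\tau,0),\qquad
(1-\eps^2\Delta)\sum_{\gamma\le N}\eps^\gamma e^{-\nu/\eps}w_\gamma=-e^{-\nu/\eps}\sum_{N-1<\gamma\le N}\eps^{\gamma+2}\Delta w_\gamma .
\]
Thus $L_\eps[h]_N$ involves only the terms of $w$ with $N-1<\gamma\le N+1$, apart from terms with derivatives of $\zeta$. The latter carry a factor $O(e^{-cr/\eps})$, where $r$ is the distance from the vertices.

\subsection{A local estimate}

\begin{Le}\label{local}
Let $D'\subset D$ be concentric discs or half-discs of different radii. In the second case, let $\ell'\subset\ell$ be their diameters. Suppose that $0<\eps\le1$, that $u\in H^2(D)$ is clamped on $\ell$ and that $f=L_\eps u\in C^\infty(\overline D)$. Put $h=u-\eps^2\Delta u$. Then for every $m$ there are $m'$ and $c$, independent of $\eps$ and $u$, such that
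\begin{eqnarray*}
&&\|h\|_{H^m(D')}+\eps^{-1}\|u-h\|_{L_2(D')}+\eps^{-1/2}\|h\|_{H^m(\ell')}+\eps^m\|u\|_{H^m(D')}\\
&&\qquad\le c\,\big(\|u\|_{L_2(D)}+\|f\|_{H^{m'}(D)}\big).
\end{eqnarray*}
\end{Le}

P r o o f.
Denote the right-hand side by $cX$. We test the equation with $\chi^4u$, where $\chi$ is a cut-off function, and use the inequality
\[
\int\chi^2|\nabla u|^2\,dx\le\delta\int\chi^4|\Delta u|^2\,dx+c_\delta\int_Du^2\,dx
\]
with small $\delta$. This bounds $\eps\Delta u$ and $\nabla u$ in $L_2$ on a smaller (half-)disc by $c(\|u\|_{L_2}+\|f\|_{L_2})$. By elliptic regularity, $u$ is smooth up to $\ell$, so the argument applies successively to the tangential derivatives. On any smaller (half-)disc, we get
\[
\eps\,\|\Delta\partial_\tau^ku\|_{L_2}+\|\partial_\tau^ku\|_{H^1}\le cX.
\]
Hence $\|\partial_\tau^k(u-h)\|_{L_2}\le c\eps X$ and $\|\partial_\tau^kh\|_{L_2}\le cX$. The equation $\partial_\nu^2h=-f-\partial_\tau^2h$ and interpolation give the estimate of $h$ in $H^m(D')$.

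The function $z=\partial_\tau^k(u-h)$ equals $-\partial_\tau^kh$ on $\ell$. By the trace inequality,
\[
\|z\|^2_{L_2(\ell')}\le c\,\|z\|_{L_2}\|z\|_{H^1}\le c\,\eps X^2.
\]
Finally, the higher normal derivatives of $u$ are estimated by means of the identity $\partial_\nu^2u=\eps^{-2}(u-h)-\partial_\tau^2u$. \hfill $\Box$

\subsection{Special solutions in a sector}

Let $K=\{r>0,\ 0<\varphi<\theta\}$ and $\mu=\pi/\theta$. We allow every $\theta>0$, regarding $K$ as a part of the Riemann surface of the logarithm. We set
\[
e_k=r^{k\mu}\sin(|k|\mu\varphi),\qquad k=\pm1,\pm2,\ldots
\]
A function is {\em quasi-homogeneous of degree} $\lambda$ if it is the product of $r^\lambda$ and a polynomial in $\log r$ with coefficients in $C^\infty([0,\theta])$. Two classical facts about the Dirichlet problem for the Laplacian will be used (see \cite{kon} and \cite[Chapter 6]{kmr}).
\begin{itemize}
\item[(K1)] Quasi-homogeneous data of degree $\lambda$ on the sides have a quasi-homogeneous harmonic extension of degree $\lambda$. If $\sin\lambda\theta\ne0$, then it is unique, and it is homogeneous for homogeneous data.
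\item[(K2)] Let $\lambda'<\lambda$. Suppose that, as $r\to\infty$, we have $\partial^\alpha h=O(r^{\lambda-|\alpha|})$ and $\partial^\alpha\Delta h=O(r^{\lambda'-2-|\alpha|})$ in $K$ for all $\alpha$, and $\partial_r^mh=O(r^{\lambda'-m})$ on the sides for all $m$. Then $h$ is a linear combination of the $e_k$ with $\lambda'<k\mu\le\lambda$, plus a remainder whose derivatives are $O(r^{\lambda''-|\alpha|})$ for each $\lambda''>\lambda'$. The same holds for $r\to0$ with reversed inequalities. In that case the condition on $\partial^\alpha h$ may be replaced by $h\in H^1$, and then only positive $k$ occur.
\end{itemize}
The equation ${\cal D}h=0$ expresses the boundary values of each coefficient of $h$ by the preceding coefficients. By (K1), we can therefore fix admissible series
\[
H_k=\sum_{m\ge0}\eps^mH_{k,m},\qquad H_{k,0}=e_k\qquad(k\ne0),
\]
with $H_{k,m}$ independent of $\eps$ and quasi-homogeneous of degree $k\mu-m$. If $\mu$ is irrational, then $\sin((k\mu-m)\theta)=\pm\sin m\theta\ne0$ for $m\ge1$. In this case the $H_{k,m}$ are unique and homogeneous.

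For the rest of this section, $\eps=1$, and $[H_k]$ is regarded as an asymptotic series for $r\to\infty$. Let ${\cal H}$ be the completion of $C_0^\infty(K)$ with respect to the scalar product
\[
\langle u,v\rangle=\int_K\big(\Delta u\,\Delta v+\nabla u\cdot\nabla v\big)\,dx.
\]
The Friedrichs inequality in the variable $\varphi$ gives, for the $L_2(K)$-norms,
\begin{equation}\label{hardy}
\|r^{-1}u\|\le c\,\|\nabla u\|,\qquad \|r^{-1}\nabla u\|\le c\,\|\nabla^2u\|=c\,\|\Delta u\|\qquad(u\in{\cal H}).
\end{equation}
We sum the harmonic part and the layers of $[H_k]$ by Borel's lemma, correct the rapidly decreasing boundary values, and multiply by a radial function $\eta$ which is zero near the vertex and one for large $r$. This gives a smooth clamped function $U_k\sim[H_k]$ such that $L_1U_k$ is rapidly decreasing with all derivatives. For $k\ge1$, we define
\[
\Psi_k=U_k+u,\qquad\mbox{where }u\in{\cal H},\quad L_1u=-L_1U_k.
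\]
By (\ref{hardy}), $u$ exists and is unique, and $\Psi_k$ does not depend on the choice of $U_k$. Thus $L_1\Psi_k=0$, and $\chi\Psi_k\in H^2_0(K)$ for every radial cut-off function $\chi$.

The next lemma is a plane analogue, for the stream function, of the asymptotics obtained by Kozlov and Rossmann \cite[Section 2]{kr} for the Stokes resolvent in a three-dimensional cone. As in their proof, the decay is improved step by step with the help of a boundary value problem for the Laplacian.

\begin{Le}\label{sector}
There are constants $c_{kl}$ such that
\[
\Psi_k\sim[H_k]+\sum_{l\ge1}c_{kl}\,[H_{-l}]\qquad\mbox{as }r\to\infty.
\]
\end{Le}

P r o o f.
We say that $u$ has order $\lambda$ if its $L_2$-norm over $K\cap\{R<r<2R\}$ is $O(R^{\lambda+1})$ as $R\to\infty$. Let $u$ be clamped and of order $\lambda\le0$, and let $L_1u$ be rapidly decreasing with all derivatives. We apply Lemma \ref{local} with $\eps=1/R$ to the function $u(Rx)$ on finitely many discs and half-discs covering $K\cap\{1\le r\le2\}$. For $h=u-\Delta u$, this yields
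\[
\partial^\alpha h=O(r^{\lambda-|\alpha|})\ \mbox{ in }K,\qquad \partial_r^mh=O(r^{\lambda-1/2-m})\ \mbox{ on }\partial K.
\]
It also shows that $u-h$ has order $\lambda-1$ and that
\begin{equation}\label{point}
\partial^\alpha u=O(r^{\lambda+2})\quad\mbox{for all }\alpha.
\end{equation}
Since $\Delta h=-L_1u$, it follows from (K2) that $u-\sum c_le_{-l}$ has order $\lambda-1/4$. Here the sum is taken over $\lambda-1/2<-l\mu\le\lambda$. Consequently, $u-\sum c_lU_{-l}$ has order $\lambda-1/4$, and this function satisfies the same assumptions as $u$.

We start with $u=\Psi_k-U_k$, which has order zero by (\ref{hardy}), and repeat the step. Each index $l$ occurs in at most two steps, and the order of the remainder tends to $-\infty$. Now (\ref{point}) gives the assertion. \hfill $\Box$

\subsection{The coefficient $\kappa(\theta)$}

For irrational $\mu$, the number $\kappa(\theta)=c_{11}$ depends only on $\theta$. We do not have a formula for it. However, it has a definite sign for $\theta>2\pi$, and this can be used for smaller angles by analytic continuation.

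\begin{Le}\label{kappa}
The function $\kappa$ has at most countably many zeros.
\end{Le}

P r o o f.
1) We first derive an integral representation. Let $\mu$ be irrational and let $N>2\mu+2$ be an integer. We put
\[
\Psi=\Psi_1,\qquad U=\eta\,[H_1]_N,\qquad f=-L_1U,\qquad u=\Psi-U.
\]
Then $f=O(r^{\mu-N})$, $u\in{\cal H}$ and $L_1u=f$. By Lemma \ref{sector}, there is $\delta>0$ such that
\[
\Psi=e_1+O(r^{\mu-\delta}),\quad u=\kappa\,e_{-1}+O(r^{-\mu-\delta}),\quad \Delta\Psi=O(r^{\mu-1}),\quad \Delta u=O(r^{-\mu-1}).
\]
The first two relations remain valid after application of $r\partial_r$, because $r\partial_re^{-\nu}=-\nu e^{-\nu}$. Let $\chi=\chi_0(r/R)$, where $\chi_0$ is a cut-off function equal to one near zero. Then
\begin{eqnarray*}
\int_K\chi f\Psi\,dx&=&\langle u,\chi\Psi\rangle-\langle\Psi,\chi u\rangle\\
&=&\int_K\partial_r\chi\,\big(\Psi\,\partial_ru-u\,\partial_r\Psi\big)\,dx+\int_K\big(\Delta u\,[\Delta,\chi]\Psi-\Delta\Psi\,[\Delta,\chi]u\big)\,dx .
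\end{eqnarray*}
As $R\to\infty$, the first integral on the right tends to $\mu\theta\kappa=\pi\kappa$, and the second is $O(R^{-1})$. Therefore
\begin{equation}\label{rep}
\pi\,\kappa(\theta)=\int_KfU\,dx+\int_Kfu\,dx.
\end{equation}

2) We fix $\theta_0>0$ and $N>2\pi/\theta_0+2$, and substitute $\varphi=\theta t$, $0<t<1$. Then
\[
\Delta=\partial_r^2+r^{-1}\partial_r+\theta^{-2}r^{-2}\partial_t^2.
\]
By (\ref{hardy}), each of these three terms is a bounded operator from ${\cal H}$ into $L_2$. So in the variables $(r,t)$, the space ${\cal H}$ is independent of $\theta$, and the form $\langle\cdot,\cdot\rangle$ is a Laurent polynomial in $\theta$ whose coefficients are bounded forms. The corresponding operator ${\cal H}\to{\cal H}^*$ is invertible at $\theta_0$. Its inverse is therefore holomorphic for complex $\theta$ near $\theta_0$.

Choose the cut-off functions $\zeta$ as fixed functions of $t$. For $m\ge1$, the function $H_{1,m}$ is a combination of
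\[
r^{\mu-m}\,\frac{\sin((\pi-m\theta)t)}{\sin m\theta}\qquad\mbox{and}\qquad r^{\mu-m}\,\frac{\sin((\pi-m\theta)(1-t))}{\sin m\theta}\,,
\]
whose coefficients are boundary values of derivatives of the preceding functions. Near $t=0$ we have $\tau=r\cos\theta t$ and $\nu=r\sin\theta t$. Moreover, ${\rm Re}\,\nu\ge crt$ there for complex $\theta$ near $\theta_0$. The same applies to the other side. Hence, after multiplication by $\prod_{m=1}^N\sin m\theta$, the functions $U$ and $f$ are holomorphic in $\theta$, and they are uniformly $O(r^{{\rm Re}\,\mu})$ and $O(r^{{\rm Re}\,\mu-N})$, respectively. Thus the right-hand side of (\ref{rep}) is meromorphic near $\theta_0$.

These local extensions agree at the real points with irrational $\mu$. It follows that $\kappa$ is the restriction of a meromorphic function in a connected neighborhood of $(0,\infty)$.

3) It remains to show that this function is not identically zero. Let $\theta>2\pi$, with irrational $\mu$, and let $v=\Psi-e_1$. Since $\mu-1<-\mu$, we now have $v=\kappa\,e_{-1}+O(r^{-\mu-\delta})$, also after application of $r\partial_r$. The function $e_1$ is harmonic, and $\chi\Psi$, $\chi v$ belong to $H^1_0(K)$. Hence the equality $\langle\Psi,\chi\Psi\rangle=0$ can be written as
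\begin{eqnarray*}
&&\int_K\chi\,\big(|\Delta\Psi|^2+|\nabla v|^2\big)\,dx+\int_K\partial_r\chi\,\big(e_1\partial_rv-v\,\partial_re_1\big)\,dx\\
&&\qquad=-\int_K\big(\Delta\Psi\,[\Delta,\chi]\Psi+v\,\partial_rv\,\partial_r\chi\big)\,dx .
\end{eqnarray*}
The right-hand side is $O(R^{2\mu-1}+R^{-2\mu})$. Letting $R\to\infty$, we obtain
\[
\pi\,\kappa(\theta)=-\int_K\big(|\Delta\Psi|^2+|\nabla v|^2\big)\,dx.
\]
This number is negative, since $e_1$ is not clamped and so $v\ne0$. \hfill $\Box$

\section{Asymptotics of the Green function in a polygon}

Now $\Omega$ is an arbitrary polygon. Near $a_j$ it coincides with a sector $K_j$, in which we use positively oriented polar coordinates $r_j,\varphi_j$. At a given vertex, the symbols $e_k$, $H_k$, $\Psi_k$ refer to this sector. Let $\Gamma$ be the additive semigroup of all numbers
\begin{equation}\label{Gamma}
\gamma=m+k_1\mu_1+\cdots+k_n\mu_n,\qquad m\in\{0,1,2,\ldots\},\quad k_j\in\{0,2,3,4,\ldots\}.
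\end{equation}
A formal series with exponents in $\Gamma$ is called a $\Gamma$-{\em series}.

\subsection{Harmonic functions with a pole at a vertex}

Let $\phi$ be a conformal map of $\Omega$ onto the upper half-plane such that the points $x_j=\phi(a_j)$ are finite. By the reflection principle, $\phi$ is holomorphic in the variable $z_j=r_j^{\mu_j}e^{i\mu_j\varphi_j}$ near $z_j=0$. Its Taylor coefficients are real, and $\phi=x_j+d_jz_j+O(|z_j|^2)$ with $d_j>0$. The function
\[
P_j=-{\rm Im}\,\frac{d_j}{\phi-x_j}
\]
is harmonic and vanishes on $\partial\Omega\setminus\{a_j\}$. Near $a_i$, it has a convergent expansion
\[
P_j=\delta_{ij}\,e_{-1}+M_{ij}\,e_1+\cdots,
\]
where the dots stand for multiples of $e_2,e_3,\ldots$ The Green function $G_0$ of the Dirichlet problem for $-\Delta$ satisfies
\begin{equation}\label{G0}
G_0(x,y)=\frac1{2\pi}\log\Big|\frac{\phi(x)-\overline{\phi(y)}}{\phi(x)-\phi(y)}\Big|=\frac1\pi\,P_j(y)\,e_1(x)+\cdots\quad\mbox{for $x$ near $a_j$}.
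\end{equation}

\begin{Le}\label{Mij}
If $i\ne j$, then $M_{ij}=d_id_j\,(x_i-x_j)^{-2}>0$. If $\Omega\subset K_j$, then $M_{jj}<0$.
\end{Le}

P r o o f.
The first assertion follows by inserting the expansion of $\phi$ at $a_i$. If $\Omega\subset K_j$, then $e_{-1}-P_j$ is harmonic in $\Omega$ and continuous in $\overline\Omega$. Its boundary values are nonnegative and not all zero. So it is positive, and Hopf's lemma in the variable $z_j$ gives $-M_{jj}>0$. \hfill $\Box$

\subsection{Matching at the vertices}

Consider one vertex, take it as the origin, and omit the index $j$. We replace $x$ by $x/\eps$ in Lemma \ref{sector} and define
\begin{equation}\label{Z}
Z_k=\eps^{k\mu}\sum_{m\ge0}\Big(H_{k,m}+\sum_{l\ge1}c_{kl}\,H_{-l,m}\Big)(x/\eps)=\sum_\delta\eps^\delta Z_{k,\delta}\,,\qquad k\ge1.
\end{equation}
The exponents are $\delta=m$ and $\delta=(k+l)\mu+m$, so they lie in $\Gamma$. The coefficient $Z_{k,\delta}$ is quasi-homogeneous of degree $k\mu-\delta$ and polynomial in $\log\eps$, and $Z_{k,0}=e_k$. The constructions of Subsection 1.1 commute with dilations. Hence $Z_k$ is admissible, and $[Z_k]$ is the expansion of $\eps^{k\mu}\Psi_k(x/\eps)$ for $r/\eps\to\infty$.

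\begin{Le}\label{match}
Let $f$ and $g$ be power series in $\eps$ whose coefficients are smooth on $\overline\Omega$ and $\partial\Omega$, respectively, and vanish in a fixed neighborhood of the vertices. Then there is a $\Gamma$-series $u$ such that $\Delta u=f$, ${\cal D}u=g$ and, at every vertex,
\begin{equation}\label{mc}
u_\gamma\sim\sum_{k\ge1}\ \sum_{\beta+\delta=\gamma}C_{k,\beta}\,Z_{k,\delta}\qquad\mbox{as }r\to0.
\end{equation}
Here $\beta,\delta\in\Gamma$, and the $C_{k,\beta}$ are polynomials in $\log\eps$ which depend on the vertex. If $f,g$ depend smoothly on a parameter, then so do $u_\gamma$ and $C_{k,\beta}$, and {\em (\ref{mc})} is locally uniform and may be differentiated in the parameter.
\end{Le}

P r o o f.
Suppose that $u_\beta$ and $C_{k,\beta}$ are known for $\beta<\gamma$. Then the equation ${\cal D}u=g$ prescribes the boundary values of $u_\gamma$. The terms of (\ref{mc}) with $\delta>0$ are also known. They are harmonic, and their degrees tend to infinity. Since ${\cal D}Z_k=0$ and (\ref{mc}) holds for the preceding coefficients, the traces of these terms form the expansion of the prescribed boundary values at the vertex.

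Let $M>1$. At each vertex, we multiply the known terms of degree $\le M$ by a cut-off function and subtract them from the unknown $u_\gamma$. For the difference, we get a Dirichlet problem whose right-hand side vanishes near the vertices and whose boundary data are $O(r^M)$, with corresponding bounds for the derivatives. It has a unique solution in $H^1(\Omega)$. By uniqueness, the resulting $u_\gamma$ does not depend on $M$. By (K2), this solution is a combination of the $e_k$, $k\ge1$, up to $O(r^{M-1})$. Its coefficients define the $C_{k,\gamma}$, and (\ref{mc}) follows.

Each step is linear and continuous with respect to finitely many $C^m$-norms of the data. This gives the last assertion. \hfill $\Box$

\subsection{The Green functions of the plane and the half-plane}

The operator $L_\eps$ has the fundamental solution
\[
E^0_\eps(x,y)=-\frac1{2\pi}\Big(\log|x-y|+{\rm K}_0\big(|x-y|/\eps\big)\Big),
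\]
where ${\rm K}_0$ is the Macdonald function. In the half-plane $\nu>0$, we write $x=(\tau,\nu)$, $y=(\tau',\nu')$, $y^*=(\tau',-\nu')$ and $Q=(\eps^{-2}+\xi^2)^{1/2}$. The clamped Green function of the half-plane is
\begin{eqnarray}
E^+_\eps(x,y)&=&E^0_\eps(x,y)-E^0_\eps(x,y^*)\nonumber\\
&&-\,\frac1\pi\int_0^\infty\eps^2(Q+\xi)\,\big(e^{-\xi\nu}-e^{-Q\nu}\big)\big(e^{-\xi\nu'}-e^{-Q\nu'}\big)\cos\xi(\tau-\tau')\,d\xi.\label{half}
\end{eqnarray}
Indeed, the normal derivative of the first line at $\nu=0$ has the Fourier transform $e^{-\xi\nu'}-e^{-Q\nu'}$, and $\eps^2(Q+\xi)(Q-\xi)=1$.

Let $D_1\subset\cdots\subset D_5$ be concentric discs or half-discs in $\Omega$ of radii $\rho,\ldots,5\rho$. In the first case we assume that $\overline D_5\subset\Omega$ and put $E_\eps=E_\eps^0$. In the second case we assume that $\overline D_5\cap\partial\Omega$ is the diameter of $D_5$ and lies in an open side. We then put $E_\eps=E^+_\eps$ and choose the function $\zeta$ of this side with support in $\nu\le\rho$. In the case of discs, the terms with $e^{-\nu/\eps}$ or $e^{-\nu'/\eps}$ in the following statements are absent.

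\begin{Le}\label{model}
For $y\in\overline D_1$ and $x\in\overline D_5$ at a distance $\ge2\rho$ from the center,
\[
E_\eps(x,y)\sim[h^0]+\eps\,e^{-\nu'/\eps}\,[h^1].
\]
Here $h^0,h^1$ are power series in $\eps$ with smooth coefficients, admissible with respect to $x$. The coefficient $h^0_0$ is the Green function of $-\Delta$ in the plane or half-plane. Furthermore, $E^+_\eps-E^0_\eps$ has an expansion in nonnegative integer powers of $\eps$ for $x,y$ in compact subsets of the open half-plane.
\end{Le}

P r o o f.
The terms with ${\rm K}_0$ are exponentially small. So only the integral in (\ref{half}) has to be considered. After any differentiation, we write it as the real part of an integral with the factor $e^{i\xi|\tau-\tau'|}$ and turn the path to the ray $\arg\xi=\pi/8$. On this ray,
\[
{\rm Re}\,Q\ge({\rm Re}\,Q^2)^{1/2}\ge\max\big(\eps^{-1},|\xi|/2\big).
\]
Since $\nu+|\tau-\tau'|\ge\rho$, the integrand is bounded by $e^{-\rho|\xi|/3}$ times a polynomial in $|\xi|$ and $1/\eps$. Thus the part $|\xi|>\eps^{-1/4}$ is negligible.

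On the remaining part, we expand $\eps Q$, $e^{\nu/\eps-\nu Q}$ and $e^{\nu'/\eps-\nu'Q}$ in powers of $\eps$. The remainders are $O(\eps^N(1+|\xi|)^{2N})$. The terms with $e^{-Q\nu}$ are exponentially small away from the side, so they may be multiplied by $\zeta$. On the support of $\zeta$ we have $|\tau-\tau'|\ge\rho/2$. Hence all the expanded terms can be integrated over the whole ray.

The logarithms in (\ref{half}) and the terms with $e^{-\xi\nu}$ give series $h^0+\eps e^{-\nu'/\eps}h^1$ which are harmonic in $x$. The terms with $e^{-Q\nu}$ give the corresponding layers (\ref{layer}), because $Q$ is the symbol of $q$. The Fourier transform of $q{\cal D}h^0$ is
\[
e^{-\xi\nu'}-\eps^2(Q+\xi)(Q-\xi)\,e^{-\xi\nu'}=0.
\]
That of $\eps q{\cal D}h^1$ is $e^{\nu'/\eps-\nu'Q}$, whose coefficients are polynomials in $\xi^2$. So ${\cal D}h^1=0$ for $\tau\ne\tau'$. The last assertion follows from the same expansion, since all terms with $e^{-Q\nu}$ or $e^{-Q\nu'}$ are then exponentially small. \hfill $\Box$

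\subsection{The regular part of the Green function}

Let $G_\eps$ be the Green function of the clamped problem for $L_\eps$ in $\Omega$. We fix a cut-off function $\chi$ which is one on $D_3$ and zero outside $D_4$. For $y\in\overline D_1$, the function $G_\eps-\chi E_\eps$ is the solution in $H_0^2(\Omega)$ of an equation with the smooth right-hand side $-[L_\eps,\chi]E_\eps$. Hence $W_\eps=G_\eps-E_\eps$ is smooth on $\overline D_1\times\overline D_1$.

We say that one of the numbers $\mu_j$, denoted by $\mu$, is {\em isolated} if it is irrational and the only representations of $2\mu$ in the form (\ref{Gamma}) are $2\mu=2\mu_i$ with $\mu_i=\mu$.

\begin{Th}\label{green}
There are $\Gamma$-series $W^{00},W^{10},W^{01},W^{11}$ with smooth coefficients on $\overline D_1\times\overline D_1$ such that
\begin{equation}\label{W}
W_\eps\sim W^{00}+\eps\,e^{-\nu/\eps}\,W^{10}+\eps\,e^{-\nu'/\eps}\,W^{01}+\eps^2e^{-(\nu+\nu')/\eps}\,W^{11}.
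\end{equation}
If $\mu$ is isolated, then
\begin{equation}\label{W1}
W^{00}_{2\mu}(x,y)=\frac{\kappa(\pi/\mu)}\pi\sum_{\mu_j=\mu}P_j(x)\,P_j(y).
\end{equation}
If $1,\mu_1,\ldots,\mu_n$ are linearly independent over ${\mathbb Q}$ and $i\ne j$, then
\begin{equation}\label{W2}
W^{00}_{2\mu_i+2\mu_j}(x,y)=\frac{\kappa(\theta_i)\,\kappa(\theta_j)}\pi\,M_{ij}\,\big(P_i(x)P_j(y)+P_j(x)P_i(y)\big).
\end{equation}
\end{Th}

P r o o f.
1) For $s=0,1$, the series $f=-[\Delta,\chi]h^s$ and $g=-{\cal D}(\chi h^s)$ vanish outside the support of $\nabla\chi$. We extend them by zero. Let $u^s$ and $C^s_{k,\beta}$ be given by Lemma \ref{match}, with $y$ as the parameter. Then $u^s$ is admissible in $D_3$, and $\chi h^s+u^s$ is admissible outside $D_2$. We consider the following functions of $x$:
\begin{eqnarray*}
&&E_\eps+[u^0]_N+\eps e^{-\nu'/\eps}\,[u^1]_N\qquad\mbox{in }D_3,\\[1ex]
&&[\chi h^0+u^0]_N+\eps e^{-\nu'/\eps}\,[\chi h^1+u^1]_N\qquad\mbox{outside $D_2$, for }\min_j r_j>\sqrt\eps,\\
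&&\sum_{\beta\le N}\ \sum_{k\mu_j\le N}\eps^{\beta+k\mu_j}\big(C^0_{k,\beta}+\eps e^{-\nu'/\eps}C^1_{k,\beta}\big)\,\Psi_k\Big(\frac{x-a_j}\eps\Big)\qquad\mbox{for }r_j<2\sqrt\eps.
\end{eqnarray*}
All of them are clamped. Let us call a function small if each of its derivatives in $x,y$ is $O(\eps^{N/2-c})$, where $c$ depends on the derivative but not on $N$.

The functions in the third line solve $L_\eps u=0$ exactly. By (\ref{mc}), the term $\eps^\gamma u^s_\gamma$ is $O((\eps/r_j)^\gamma)$ near $a_j$, up to powers of $\log\eps$. The same holds for the terms of the layers, and each differentiation costs at most a factor $1/\eps$. By the end of Subsection 1.1, the first two functions therefore satisfy the equation for $G_\eps$ up to a small error.

By Lemma \ref{model}, their difference is small in $D_3\setminus D_2$. In the region $\sqrt\eps<r_j<2\sqrt\eps$, the term $\eps^{\beta+\delta}C^s_{k,\beta}Z_{k,\delta}$ has the size $\eps^{\beta+(\delta+k\mu_j)/2}$ up to logarithms, and so does the corresponding term of the layers. It follows from (\ref{mc}) and Lemma \ref{sector} that the second and third functions both differ by a small function from the sum of these terms over $\beta+\delta\le N$, $k\mu_j\le N$.

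We join the functions by a partition of unity whose derivatives of order $m$ are $O(\eps^{-m/2})$, and call the result $G_{\eps,N}$. Then $G_\eps-G_{\eps,N}\in H^2_0(\Omega)$, and $L_\eps(G_\eps-G_{\eps,N})$ is small. We apply the energy inequality
\[
\|u\|_{H^1(\Omega)}\le c\,\|L_\eps u\|_{L_2(\Omega)}
\]
and Lemma \ref{local} to $G_\eps-G_{\eps,N}$ and to its derivatives in $y$. This shows that $G_\eps-G_{\eps,N}$ is small on $\overline D_1\times\overline D_1$. In $D_3$, the layers of $u^0$ and $u^1$ are $\Gamma$-series multiplied by $\eps$. Since $N$ is arbitrary, we obtain (\ref{W}) with $W^{00}=u^0$.

2) The function $\chi h^0_0+u^0_0$ is $G_0$. By (\ref{G0}), we have $C^0_{1,0}=P_j(y)/\pi$ at the vertex $a_j$. If $\gamma>0$ and $\gamma\notin1+\Gamma$, then $u^0_\gamma$ is harmonic and vanishes on the open sides. It is then determined by the terms of (\ref{mc}) with $\delta>0$.

Let $\gamma=2\mu$ with isolated $\mu$. Then $\gamma\notin1+\Gamma$. By the form of the exponents in (\ref{Z}), a term with $\delta>0$ occurs only at the vertices with $\mu_j=\mu$, and only for $\beta=m=0$, $k=l=1$. This term is $C^0_{1,0}\,\kappa(\theta_j)\,e_{-1}$, which proves (\ref{W1}).

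Under the independence assumption, every $\mu_j$ is isolated. Formula (\ref{W1}) then shows that
\[
C^0_{1,2\mu_j}=\pi^{-1}\kappa(\theta_j)\,M_{ij}\,P_j(y)\quad\mbox{at the vertex }a_i,\ i\ne j.
\]
The number $\gamma=2\mu_i+2\mu_j$ is not in $1+\Gamma$. For this $\gamma$, the only terms with $\delta>0$ are $C^0_{1,2\mu_j}\,\kappa(\theta_i)\,e_{-1}$ at $a_i$ and the analogous term at $a_j$. Since $M_{ij}=M_{ji}$, we get (\ref{W2}). \hfill $\Box$

\section{The eigenvalue problem}

Let $\psi_k$ be eigenfunctions of (\ref{buck}) such that $\int_\Omega\nabla\psi_k\cdot\nabla\psi_l\,dx=\delta_{kl}$. Then $G_\eps$ is the kernel of the operator $\sum(1+\eps^2\Lambda_k)^{-1}\psi_k\otimes\psi_k$. We express a sum over the eigenvalues by the values of $G_\eps$ away from the vertices, and then apply Theorem \ref{green}.

\subsection{A trace formula}

Let $\chi(r)$ be a cut-off function, equal to one near zero, with sufficiently small support. The vector field $Y=\sum_j\chi(r_j)\,(x-a_j)$ is tangent to $\partial\Omega$. We introduce the bilinear forms
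\begin{eqnarray*}
A(u,v)&=&\int_\Omega\Delta u\,\Big(2\,[\Delta,Y\cdot\nabla]\,v-(2+\nabla\cdot Y)\,\Delta v\Big)\,dx,\\
B(u,v)&=&\sum_{j=1}^n\int_\Omega r_j\,\chi'(r_j)\,\big(\partial_{r_j}u\,\partial_{r_j}v-r_j^{-2}\,\partial_{\varphi_j}u\,\partial_{\varphi_j}v\big)\,dx.
\end{eqnarray*}
They contain only derivatives of order one or two. Their coefficients vanish near the vertices, where $[\Delta,Y\cdot\nabla]=2\Delta$ and $\nabla\cdot Y=2$. The following lemma is a form of Rellich's identity \cite{rel}.

\begin{Le}\label{rellich}
For every $k$, we have $B(\psi_k,\psi_k)-\Lambda_k^{-1}A(\psi_k,\psi_k)=2$. Furthermore,
\begin{equation}\label{BP}
B(P_i,P_j)=\pi\,(\mu_i+\mu_j)\,M_{ij}\qquad\mbox{for all }i,j.
\end{equation}
\end{Le}

P r o o f.
We omit the index $k$. The flow of $Y$ maps $\Omega$ onto itself. Let $\psi^t\in H^2_0(\Omega)$ be the composition of $\psi$ with this flow, and let
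\[
J(t)=\int_\Omega\big(|\Delta\psi^t|^2-\Lambda\,|\nabla\psi^t|^2\big)\,dx .
\]
A change of variables shows that $J$ is smooth and that
\[
J'(0)=2\Lambda+A(\psi,\psi)-\Lambda B(\psi,\psi).
\]
By (\ref{buck}), the integral $J(t)$ does not change if $\psi^t$ is replaced by $\psi^t-\psi$. Since $\psi\in H_0^2(\Omega)$, it follows that $J(0)=0$ and
\[
J(t)\ge-\Lambda\,\|\nabla(\psi^t-\psi)\|^2_{L_2}\ge-ct^2.
\]
Hence $J'(0)=0$, which is the first assertion.

If $u=\sum u_ke_k$ and $v=\sum v_ke_k$ near a vertex of angle $\theta=\pi/\mu$, then orthogonality gives
\[
\int_0^\theta\big(r^2\,\partial_ru\,\partial_rv-\partial_\varphi u\,\partial_\varphi v\big)\,d\varphi=-\pi\mu\sum_{k\ne0}k^2u_kv_{-k}.
\]
So this vertex contributes $\pi\mu\sum k^2u_kv_{-k}$ to $B(u,v)$. This implies (\ref{BP}). \hfill $\Box$ \\

To obtain convergent series, we take finite differences in $\eps$. Let
\[
(Sf)(\eps)=f(2\eps),\qquad \Pi=\prod_{m=0}^4\big(S-4^{-m}\big),\qquad \sigma(\gamma)=\prod_{m=0}^4\big(2^\gamma-4^{-m}\big).
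\]
Then $\Pi\eps^\gamma=\sigma(\gamma)\,\eps^\gamma$. The factor $\sigma(\gamma)$ is positive for $\gamma>0$ and vanishes for $\gamma=0,-2,\ldots,-8$. We define the rational function $\Phi$ and the trace $T$ by
\[
\Phi(\eps^2\Lambda)=\Pi\,\frac1{1+\eps^2\Lambda}\,,\qquad T(\eps)=\sum_{k\ge1}\Phi(\eps^2\Lambda_k).
\]
Then $\Phi(t)=O(t^{-5})$ as $t\to\infty$. Since $\Pi1=0$, we have
\[
\Pi G_\eps=\sum_k\Phi(\eps^2\Lambda_k)\,\psi_k(x)\psi_k(y),\qquad
\Pi(\eps^2G_\eps)=-\sum_k\Lambda_k^{-1}\Phi(\eps^2\Lambda_k)\,\psi_k(x)\psi_k(y).
\]
By the minimax principle, $\Lambda_k$ is not less than the $k$th Dirichlet eigenvalue of $-\Delta$. So $\Lambda_k\ge ck$. Away from the vertices, local elliptic estimates give $\|\psi_k\|_{C^2}\le c\|\psi_k\|_{H^4}\le c\Lambda_k^{3/2}$. Hence both series converge uniformly there, with the derivatives up to order two in each variable.

For a kernel $F(x,y)$, let $A\{F\}$ and $B\{F\}$ be obtained from $A(u,v)$ and $B(u,v)$ by replacing each product $\partial^\alpha u\,\partial^{\alpha'}v$ with $\partial_x^\alpha\partial_y^{\alpha'}F|_{y=x}$. Lemma \ref{rellich} now yields the trace formula
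\begin{equation}\label{tf}
2\,T(\eps)=B\{\Pi G_\eps\}+A\{\Pi(\eps^2G_\eps)\}.
\end{equation}

\subsection{Asymptotics of the trace}

\begin{Th}\label{trace}
For every polygon, there are polynomials $T_\gamma$ in $\log\eps$ such that
\[
T(\eps)\sim\eps^{-2}\,T_{-2}+\eps^{-1}\,T_{-1}+\sum_{\gamma\in\Gamma}\eps^\gamma\,T_\gamma\qquad\mbox{as }\eps\to0.
\]
If $\mu$ is isolated, then
\begin{equation}\label{T1}
T_{2\mu}=\sigma(2\mu)\,\mu\,\kappa(\pi/\mu)\sum_{\mu_j=\mu}M_{jj}.
\end{equation}
If $1,\mu_1,\ldots,\mu_n$ are linearly independent over ${\mathbb Q}$ and $i\ne j$, then
\begin{equation}\label{T2}
T_{2\mu_i+2\mu_j}=\sigma(2\mu_i+2\mu_j)\,(\mu_i+\mu_j)\,\kappa(\theta_i)\,\kappa(\theta_j)\,M_{ij}^2.
\end{equation}
\end{Th}

P r o o f.
We cover the supports of the coefficients of $A$ and $B$ by finitely many sets $D_1$ as in Subsection 2.3, where half-discs include their diameters. We insert a partition of unity in (\ref{tf}) and write $G_\eps=E_\eps+W_\eps$ on each set.

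1) The kernels $E_\eps$ contribute only integer exponents. To see this, note that $\Pi E_\eps=\Pi G_\eps-\Pi W_\eps$ has continuous derivatives up to order two in each variable. The same is true for $\Pi(\eps^2E_\eps)$. By dilation and translation invariance,
\[
\partial_x^\alpha\partial_y^{\alpha'}\,\Pi(\eps^{2s}E_\eps)\big|_{y=x}=\eps^{2s-|\alpha|-|\alpha'|}\,b(\nu/\eps)\qquad(s=0,1,\ \ 1\le|\alpha|,|\alpha'|\le2),
\]
with a continuous function $b$ on $[0,\infty)$. The exponents which occur in (\ref{tf}) are at least $-2$. For $E^0_\eps$, the function $b$ is constant. For $E^+_\eps$, we apply the last assertion of Lemma \ref{model} with $\nu=\nu'=1$. It shows that $b(t)$ has an expansion in nonnegative integer powers of $1/t$ as $t\to\infty$.

After integration in $\tau$, we are left with integrals $\int_0^\infty g(\nu)\,b(\nu/\eps)\,d\nu$, where $g\in C_0^\infty({\mathbb R})$. We write
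\[
b(t)=\sum_{m=0}^Nb_m\,(1+t)^{-m}+O\big((1+t)^{-N-1}\big).
\]
By Taylor's formula for $g$, the remainder contributes a polynomial in $\eps$ plus $O(\eps^N)$. The integral $\int_0^\infty g(\nu)(\nu+\eps)^{-1}d\nu$ is the sum of $-g(-\eps)\log\eps$ and a smooth function of $\eps$. The integrals with higher powers of $(\nu+\eps)^{-1}$ follow by differentiation. Altogether, we get an expansion in $\eps^m$ and $\eps^m\log\eps$ with integer $m\ge-2$.

2) We insert (\ref{W}) into $B\{W_\eps\}+\eps^2A\{W_\eps\}$. The form $B$ contains one derivative in each variable, and $A$ contains at most two. Hence the last three terms of (\ref{W}) give integrands which are $\Gamma$-series multiplied by $e^{-\nu/\eps}$ or $e^{-2\nu/\eps}$. By Watson's lemma, their integrals have expansions with exponents in $1+\Gamma$. The same holds for $\eps^2A\{W^{00}\}$. The remaining term $B\{W^{00}\}$ is a $\Gamma$-series. The operator $\Pi$ produces no new exponents, so the expansion of $T$ is proved.

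The exponents $\gamma$ in (\ref{T1}) and (\ref{T2}) are not integers and do not belong to $1+\Gamma$. By Theorem \ref{green}, the coefficients $W^{00}_\gamma$ contain no logarithms and are given by the same formula on all sets $D_1$. Thus $2T_\gamma=\sigma(\gamma)\,B\{W_\gamma^{00}\}$. It remains to use (\ref{W1}), (\ref{W2}) and (\ref{BP}). \hfill $\Box$

\subsection{Determination of the polygon}

Let ${\cal F}$ be the vector space over ${\mathbb Q}$ spanned by $1$ and by all irrational $\mu>0$ with $\kappa(\pi/\mu)=0$. It is countable by Lemma \ref{kappa}. As in the introduction, the angles of $\Omega$ are {\em generic} if $\mu_1,\ldots,\mu_n$ are linearly independent over ${\mathbb Q}$ modulo ${\cal F}$. Then all $\kappa(\theta_j)$ are nonzero, and (\ref{T1}), (\ref{T2}) apply.

A nontrivial combination $\sum s_j/\theta_j$ is a rational function on the hyperplane $\sum\theta_j=(n-2)\pi$. It has a pole along $\theta_j=0$ if $s_j\ne0$, so it is not constant. Hence the nongeneric angles lie in countably many proper algebraic subsets of this hyperplane. In particular, they form a set of measure zero and of the first category.

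Two polygons are called {\em almost isospectral} if their sequences of eigenvalues, with multiplicities, coincide after finitely many terms are removed from each. A single eigenvalue contributes to $T$ a function which is analytic at $\eps=0$. So almost isospectral polygons have the same $T_\gamma$ for noninteger $\gamma$. In particular, they have the same set
\[
\Sigma=\{\gamma\notin{\mathbb Z}:\ T_\gamma\ne0\}.
\]
Quantities which belong to a second polygon $\Omega'$ are marked with a prime.

\begin{Le}\label{angles}
Let $\Omega$ and $\Omega'$ be almost isospectral, and let the angles of $\Omega$ be generic. Suppose that one of the conditions {\em (i)--(iii)} of the introduction holds. Then $n'=n$, and the angles of $\Omega'$ are a permutation of those of $\Omega$.
\end{Le}

P r o o f.
1) We begin with the case (iii). Consider any convex polygon and any rational vector space $V$ with ${\cal F}\subset V\subset{\mathbb R}$. If $V$ contains all $\mu_j$, then $\Sigma\setminus V$ is empty. Otherwise, let $\mu$ be the smallest $\mu_j$ outside $V$. Every representation (\ref{Gamma}) of a number $\gamma\notin V$ contains a term $k_j\mu_j$ with $k_j\ge2$ and $\mu_j\ge\mu$. Hence $\gamma\ge2\mu$, and $\mu$ is isolated. By (\ref{T1}) and Lemma \ref{Mij}, we have $T_{2\mu}\ne0$. Therefore
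\[
\min(\Sigma\setminus V)=2\min\{\mu_j:\ \mu_j\notin V\}.
\]
We number the vertices of $\Omega$ so that $\mu_1<\cdots<\mu_n$, and apply this to both polygons with $V={\cal F}+{\mathbb Q}\mu_1+\cdots+{\mathbb Q}\mu_{j-1}$. It follows that each $\theta_j$ is an angle of $\Omega'$. The corresponding exterior angles already have the sum $2\pi$. So the convex polygon $\Omega'$ has no other vertices.

2) We turn to the cases (i) and (ii). By (\ref{T2}) and Lemma \ref{Mij},
\begin{equation}\label{pairs}
2\mu_i+2\mu_j\in\Sigma\subset\Gamma'\qquad\mbox{for }i\ne j.
\end{equation}
Since $n\ge3$, each $\mu_i$ is a rational combination of $1,\mu'_1,\ldots,\mu'_{n'}$. Thus the $\mu'_k$ span a space of dimension at least $n$ modulo ${\cal F}$. In the case (i), this implies that $n'=n$ and that the angles of $\Omega'$ are generic. In the case (ii), we get $n'=n$ by symmetry. Triangles are covered by part 1), so we assume $n\ge4$.

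We write $\mu_i=s_{i0}+\sum_{k=1}^ns_{ik}\,\mu'_k$ with rational $s_{ik}$. The matrix ${\bf s}=(s_{ik})_{i,k\ge1}$ is invertible. By (\ref{pairs}) and (\ref{Gamma}),
\[
s_{i0}+s_{j0}\ge0,\qquad s_{ik}+s_{jk}\in\{0\}\cup[1,\infty)\qquad(i\ne j,\ k\ge1).
\]
In particular, the sum of two or more entries of a column is nonnegative. Each column of ${\bf s}$ is nonzero, so it contains a pair with sum $\ge1$. Since $n-2\ge2$, the sum of the whole column is $\ge1$. Consequently, $\sum\mu_i\ge\sum\mu'_k$.

By symmetry, equality holds. Hence all $s_{i0}$ vanish, and each column of ${\bf s}$ has the sum one. Every pair in a column therefore has the sum $0$ or $1$. Choose a pair with sum $1$. The other entries then have the sum zero.

If $n\ge5$, these other entries vanish, because their pair sums are nonnegative. The two chosen entries are then pair sums themselves, so they are $0$ and $1$. Thus ${\bf s}$ is a permutation matrix.

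If $n=4$, the other entries are $t$ and $-t$. For $t=0$ we again get a coordinate vector. For $t\ne0$, each chosen entry $z$ satisfies $\{z+t,z-t\}=\{0,1\}$, and the column is a permutation of $(\frac12,\frac12,\frac12,-\frac12)$. All columns of ${\bf s}$ thus have length one, and the same is true for ${\bf s}^{-1}$. By Hadamard's inequality, ${\bf s}$ is orthogonal. Columns of different kinds are never orthogonal. So either ${\bf s}$ is a permutation matrix, or each of its rows contains the entry $-\frac12$.

In the latter case, none of the numbers $2\mu_j$ belongs to $\Gamma'$. But a quadrilateral is contained in one of the sectors $K_j$: take any vertex if it is convex, and the reentrant vertex otherwise. For this $j$, Lemma \ref{Mij} and (\ref{T1}) give $2\mu_j\in\Sigma\subset\Gamma'$. This contradiction shows that ${\bf s}$ is a permutation matrix. \hfill $\Box$ \\

Once the angles are known, the coefficients (\ref{T2}) give the conformal map. This leads to the main result.

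\begin{Th}\label{main}
Let $\Omega$ be a polygon with $n$ vertices and generic angles. Let $\Omega'$ be a polygon which is isospectral, or only almost isospectral, to $\Omega$ for the Stokes problem {\em (\ref{stokes})} or, equivalently, for the buckling problem {\em (\ref{buck})}. Suppose that $\Omega'$ has at most $n$ vertices, or that its angles are generic, or that both polygons are convex. Then $\Omega'$ is congruent to $\Omega$.
\end{Th}

P r o o f.
By Lemma \ref{angles}, we can number the vertices, not necessarily in cyclic order, so that $\theta'_j=\theta_j$ for all $j$. Since $\kappa(\theta_j)\ne0$, formula (\ref{T2}) and Lemma \ref{Mij} give $M_{ij}=M'_{ij}$ for $i\ne j$. For four distinct indices,
\[
\frac{M_{ij}\,M_{kl}}{M_{ik}\,M_{jl}}=\Big(\frac{(x_i-x_k)(x_j-x_l)}{(x_i-x_j)(x_k-x_l)}\Big)^2.
\]
So the squares of all cross ratios are the same for the points $x_j$ and $x'_j$. If $t$ is a cross ratio of four points, then $1-t$ is their cross ratio in another order, and $t$ is determined by $t^2$ and $(1-t)^2$. Hence the cross ratios themselves agree. The real M\"obius transformation $\omega$ with $\omega(x_j)=x'_j$ for $j=1,2,3$ therefore satisfies this equality for all $j$.

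Replacing $\Omega'$ by its mirror image and $x'_j$ by $-x'_j$ if necessary, we may assume that $\omega$ preserves the upper half-plane. The inverses of $\omega\circ\phi$ and of the conformal map of $\Omega'$ are then Schwarz--Christoffel maps with the same parameters and the same angles. Consequently, there is a similarity of $\Omega$ onto $\Omega'$ which takes $a_j$ to $a'_j$. If $\lambda$ is its ratio, then $M'_{12}=\lambda^{-\mu_1-\mu_2}M_{12}$. Thus $\lambda=1$. \hfill $\Box$

\end{document}
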